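\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathbb{S}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\La}{\Lambda}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sep}{\operatorname{Sep}}

\title[Universal arm exponents in 3D]{Universal arm exponents and the number
of spanning clusters in 3D critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

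\begin{document}

\begin{abstract}
We determine three arm exponents of critical bond percolation on $\ZZ^3$
exactly, with bounds that are sharp up to constants. Two distinct long clusters
meet at the boundary of a half-space with exponent $3$, and at the edge of a
planar slit with exponent $2$. In the bulk, two distinct long clusters, one of
which has two disjoint arms, meet with exponent $3$. We also show that a cube
is spanned by at least $k$ distinct clusters with probability
$\exp(-\Theta(k^{3/2}))$, as conjectured by Aizenman \cite{Ai97}. The proofs
build on the recent single-cluster estimates of Feng \cite{Fe26} and of Guo, Li
and Zeng \cite{GLZ26}.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

We study critical bond percolation on $\ZZ^3$ and denote its law by $\PP$.
Background can be found in \cite{Gr99}. Let $|\cdot|$ be the maximum norm. For
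$z\in\RR^3$ and $n\geq0$ put
\[
  \La_n(z):=\{x\in\ZZ^3:|x-z|\leq n\},\qquad \La_n:=\La_n(0).
\]
We identify a set $U$ of vertices with the subgraph it induces, and write
$\partial U$ for the set of its vertices which have a neighbour outside $U$.
As usual, $U\lr U'$ means that an open path joins $U$ to $U'$. Let
\[
  \pi(n):=\PP(0\lr\partial\La_n),\qquad
  \pi(r,n):=\PP(\La_r\lr\partial\La_n).
\]
We write $f\asymp g$ when $f/g$ is bounded above and below by positive
constants.

Improving on Borgs, Chayes, Kesten and Spencer \cite{BCKS99}, Kiss \cite{Ki14}
derived large deviation bounds for the largest critical cluster from two
assumptions on $\pi$: quasi-multiplicativity and a polynomial lower bound. He
noted that his method applies to events with several arms whenever these
satisfy similar assumptions, and that the outcome depends on whether their
exponent lies below or above the dimension. For one arm in three dimensions,
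both assumptions follow from a recent result.

\begin{thm}[Theorem 1.1 of \cite{GLZ26}]\label{thm:GLZ}
There are $0<\kappa\leq a<1$ and $c,C,K_0\in(0,\infty)$ such that for
$1\leq r\leq n$ and $n\leq|x|\leq2n$,
\begin{gather}
  c\,(r/n)^a\leq \pi(n)/\pi(r)\asymp\pi(r,n)\leq C(r/n)^\kappa,
  \label{eq:onearm}\\
  \PP(0\lr x\text{ in }\La_{K_0n})\asymp\pi(n)^2.\label{eq:twopoint}
\end{gather}
\end{thm}

Theorem \ref{thm:GLZ} does not give the existence, let alone the value, of an
arm exponent. We obtain both for certain events involving two clusters.

Let $\HH$ be the half-space $\{x\in\ZZ^3:x_3\geq0\}$. Let $\SL$ be the slit
space, obtained from $\ZZ^3$ by deleting the edges $\{x,x+\mathbf e_3\}$ with
$x_3=0$ and $x_1<0$. For integers $r<n$, the annulus $A(r,n)$ is the graph
$\La_n$ without the edges of $\La_r$. An open cluster of $A(r,n)$ is
\emph{crossing} if it meets both $\La_r$ and $\partial\La_n$. For
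$G\in\{\ZZ^3,\HH,\SL\}$, let $\alpha^G_k(r,n)$ be the probability that
$A(r,n)\cap G$ has at least $k$ crossing clusters, and set
$\alpha_k^G(n,n):=1$.

Finally, remove the edge $\{0,\mathbf e_1\}$ from $\La_n$. Let $\psi(n)$ be the
probability that in the remaining graph $0\lr\partial\La_n$, there are two
edge-disjoint open paths from $\mathbf e_1$ to $\partial\La_n$, and
$0\nlr\mathbf e_1$. Our main result is the following.

\begin{thm}[Universal exponents]\label{thm:main}
Uniformly in $1\leq r<n$,
\begin{equation}\label{eq:main}
  \alpha_2^{\HH}(r,n)\asymp(r/n)^3,\qquad
  \alpha_2^{\SL}(r,n)\asymp(r/n)^2,\qquad
  \psi(n)\asymp n^{-3}.
\end{equation}
\end{thm}

Our second result is a large deviation bound for the number of macroscopic
clusters. Let $N_n$ be the number of open clusters of $\La_n$ which meet both
faces $\{x_1=-n\}$ and $\{x_1=n\}$.

\begin{thm}\label{thm:span}
There are constants $c_1,c_2,c_3>0$ such that for $n\geq1$ and
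$1\leq k\leq(2n+1)^2$,
\[
  \exp(-c_1k^{3/2})\leq\PP(N_n\geq k)\leq\exp(-c_2k^{3/2}).
\]
Moreover, for $k\geq1$, $r\geq c_3\sqrt k$ and $n\geq2r$,
\[
  (r/n)^{c_1k^{3/2}}\leq\alpha^{\ZZ^3}_k(r,n)\leq(r/n)^{c_2k^{3/2}}.
\]
\end{thm}

The first two estimates in \eqref{eq:main} rest on a separation argument for
distinct clusters, which gives the following.

\begin{thm}\label{thm:qm}
Let $k\geq1$ and $G\in\{\ZZ^3,\HH,\SL\}$. There is $r_0=r_0(k)$ such that, with
constants depending only on $k$,
\[
  \alpha_k^G(r,t)\,\alpha_k^G(t,n)\asymp\alpha_k^G(r,n)
  \qquad\text{for } r_0\leq r\leq t\leq n.
\]
\end{thm}

\begin{rems*}
\begin{enumerate}[i)]
\item In the plane, the five-arm exponent and the half-plane three-arm exponent
  both equal $2$, and this can be shown without conformal invariance
  \cite{KSZ98,LSW02,No08}. The estimates for $\psi$ and $\alpha_2^\HH$ are
  their three-dimensional counterparts. They lie exactly at the threshold
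  between the two cases of \cite[Remark vi)]{Ki14}. We are not aware of an
  earlier exact determination of an arm exponent for Bernoulli percolation on
  $\ZZ^3$.
\item The half-space exponent agrees with the prediction from physics that the
  surface energy has scaling dimension $d$ at an ordinary transition
  \cite{BC87}. The proof also shows that moving a flat boundary by one lattice
  spacing changes the probability of a suitable connection at scale $n$ by an
  amount of order exactly $1/n$.
\item Aizenman \cite{Ai97} proved the planar version of the first part of
  Theorem \ref{thm:span}, with $k^2$ in the exponent, and conjectured the
  exponent $k^{d/(d-1)}$ below the upper critical dimension. Our lower bound
  follows his picture of $k$ parallel tubes.
\item As in the plane, Theorem \ref{thm:main} is proved by counting special
  points. The planar proofs obtain these points from extremal crossings, which
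  are not available here. We use instead a continuous displacement of the
  boundary, and last pivotal edges. The recursion in Section \ref{ssec:qm} and
  the differential inequality in Section \ref{ssec:bdry} follow schemes of
  Kesten \cite{Ke87}. Conditioning alternately on two clusters, as we do in
  Section \ref{ssec:reroute}, is a device from \cite{BHK06}. The hitting
  estimates of Section \ref{ssec:corr} are variants of those in
  \cite[Section 2]{GLZ26}.
\item Apart from classical tools we use only Theorem \ref{thm:GLZ} and Theorem
  \ref{thm:Feng} below. Both are taken from recent preprints, and
  \cite{GLZ26} in turn relies on an annulus estimate from a companion paper
  announced there.
\item We do not settle the assumptions of \cite{Ki14} in dimensions four and
  five. Nor do we prove the existence of the one-arm exponent on $\ZZ^3$.
\end{enumerate}
\end{rems*}

\subsection*{Organization of the paper}
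Section \ref{sec:pre} develops tools for extending one cluster while keeping it
apart from others. We prove Theorem \ref{thm:span} in Section \ref{ssec:span}
and Theorem \ref{thm:qm} in Section \ref{ssec:qm}. Theorem \ref{thm:main} is
proved in Sections \ref{ssec:bdry} and \ref{ssec:bulk}.

\section{Notation and preliminaries}\label{sec:pre}

The letters $c,C$ denote positive constants which may change from line to line.
We use the Harris and BK inequalities, Russo's formula and Menger's theorem
freely. We write $\calC(S)$ for the union of the open clusters which meet $S$.
Conditioning on $\calC(S)$ means revealing all edges that touch it; the other
edges remain independent. By \eqref{eq:onearm}, all clusters are almost surely
finite.

We need a slightly larger class of measures. Let $\KK$ be one of the open cones
\[
  \RR^3,\qquad\{x_3>0\},\qquad\RR^3\setminus\{x_3=0,\ x_1\leq0\}.
\]
A product measure with edge probabilities $p_f\leq p_c$ is \emph{admissible} if
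$p_f=p_c$ when both ends of $f$ lie in $\KK$, and $p_f=0$ when an end of $f$
lies outside $\overline\KK$. Critical percolation on $\ZZ^3$, $\HH$ and $\SL$
is admissible. In this section and in Section \ref{ssec:qm}, $\PP$ is any
admissible measure and the constants do not depend on it. The function $\pi$
always refers to $\ZZ^3$.

\subsection{Closed walls}

\begin{lemma}\label{lem:wall}
For every $t>0$ there is $c(t)>0$ such that for all $n\geq1$ and $z\in\RR^3$,
with probability at least $c(t)$ no open path of diameter at least $tn$ meets
$\La_n(z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:onearm} there is $M$ with $\pi(r,Mr)\leq1/2$ for all $r\geq1$.
Cover $\La_n(z)$ by boundedly many boxes of radius $r=\lfloor tn/(3M)\rfloor$
and apply the Harris inequality. If $r=0$, then $n$ is bounded and we close all
edges touching $\La_n(z)$.
\end{proof}

For $\ell\geq2$ let $\Phi(z,\ell)$ be the maximal number of edge-disjoint open
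paths from $\La_\ell(z)$ to $\partial\La_{2\ell}(z)$. Lemma \ref{lem:wall} and
the BK inequality give
\begin{equation}\label{eq:flow}
  \PP(\Phi(z,\ell)\geq j)\leq(1-c)^j .
\end{equation}

The event $\{U\nlr U'\}$ is decreasing and does not depend on the edges of $U$.
Conditioning on these edges and applying the Harris inequality, we get:

\begin{obs}\label{obs:confine}
If $\calG$ is decreasing in the edges which are not edges of $U$, then
$\PP(\calG,\,U\nlr U')\geq\PP(\calG)\,\PP(U\nlr U')$.
\end{obs}

Next we show that long open paths do not stay close to a plane.

\begin{lemma}\label{lem:slab}
For all $\eta,\eps>0$ there is $\eta'>0$ such that for large $m$, with
probability at least $1-\eps$ the set $\La_{4m}\cap\{|x_3|\leq\eta'm\}$
contains no open path of diameter at least $\eta m/2$.
\end{lemma}

\begin{proof}
By monotonicity we may work on $\ZZ^3$. For integers $h\geq1$ and $M\geq4$, let
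$q$ be the probability that $\La_{Mh}\lr\partial\La_{2Mh}$ inside the slab
$\{|x_3|\leq h\}$. This event has at least $M/3$ independent vertical
translates, each of which implies $\La_{Mh}\lr\partial\La_{2Mh}$. Hence
$(1-q)^{M/3}\geq c$, so that $q\leq C/M$.

Tile the slab by boxes of horizontal radius $Mh$, and call a tile bad if the
corresponding horizontal translate of the event occurs. The bad tiles form a
planar process with bounded range of dependence and density $q$. A path as in
the statement gives a $*$-connected set of at least $c\eta m/(Mh)$ bad tiles,
provided $\eta m\geq10Mh$. For a large fixed $M$, a Peierls argument bounds its
probability by $C(m/h)^2e^{-c\eta m/h}$. Take $h=\lceil\eta'm\rceil$ with
$\eta'$ small.
\end{proof}

\subsection{Corridors}\label{ssec:corr}

Since $1-(1-q)^{1/3}\geq q/3$, Feng's path comparison inequality implies the
following.

\begin{thm}[Theorem 2 of \cite{Fe26}]\label{thm:Feng}
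Consider independent bond percolation with arbitrary edge probabilities on a
finite graph, possibly with parallel edges. For vertex sets $A,T$ and a vertex
$o\notin A$,
\[
  \PP(o\lr A,\ o\lr T)\geq\tfrac13\,\PP(o\lr A)\,\min_\gamma\PP(\gamma\lr T).
\]
The minimum is over the vertex sets of deterministic self-avoiding paths from
$o$ to $A$.
\end{thm}

Set $K:=6K_0+3$, where we may assume $K_0\geq1$.

\begin{lemma}\label{lem:hit}
Let $\ell\geq2$, and let $\gamma,\gamma'\subseteq\La_{3\ell}(z)$ be connected
sets of diameter at least $\ell/2$. For critical percolation on $\ZZ^3$,
$\PP(\gamma\lr\gamma'\text{ in }\La_{K\ell}(z))\geq c$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Choose $x\in\gamma$ and $x'\in\gamma'$ with
$|x-x'|\geq\ell/4$, and put $m=\lfloor\ell/40\rfloor$. For $0\leq i\leq m$
choose $w_i\in\gamma$ and $w_i'\in\gamma'$ at distance $i$ from $x$ and $x'$,
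respectively. Let $Z$ count the pairs $(i,j)$ with $w_i\lr w_j'$ in
$\La_{K\ell}(z)$. By Theorem \ref{thm:GLZ}, $\EE Z\geq cm^2\pi(m)^2$.

With $t=|w_i-w_{i'}|\geq|i-i'|$ we have
\[
  \PP\big(w_i\lr\partial\La_{4m}(x),\ w_{i'}\lr\partial\La_{4m}(x)\big)
  \leq C\pi(t)\pi(m).
\]
Indeed, for $1\leq t\leq m$ independence bounds the left side by
$\pi(t/3)^2\pi(2t,3m)$, and \eqref{eq:onearm} applies. For $t>m$ we drop the
last factor, and the case $t=0$ is clear. The same bound holds around $x'$, and
the boxes $\La_{4m}(x)$ and $\La_{4m}(x')$ are disjoint. Since $a<1$, we have
$\sum_{t=0}^m\pi(t)\leq Cm\pi(m)$. Thus $\EE Z^2\leq Cm^4\pi(m)^4$, and the
second moment method finishes the proof.
\end{proof}

A \emph{corridor} of length $L$ is a sequence of \emph{cells}
$Q_j=\La_{\ell_j}(z_j)$, $1\leq j\leq L$, with $\ell_j\geq2$,
$|z_{j+1}-z_j|\leq\ell_j$ and $1/2\leq\ell_{j+1}/\ell_j\leq2$. Its \emph{body}
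and its \emph{sleeve} are
\[
  V:=\bigcup_j\La_{K\ell_j}(z_j),\qquad V^+:=\bigcup_j\La_{2K\ell_j}(z_j).
\]
We always require $V^+\subseteq\KK$, so that the edges of the sleeve are
critical. By \eqref{eq:flow} and the Harris inequality,
\begin{equation}\label{eq:sleeve}
  \PP(V\nlr\partial V^+)\geq c^L .
\end{equation}

\begin{lemma}\label{lem:corr}
Let $H$ be a finite subgraph of $\ZZ^3$ containing $V$, and let $o,o'\notin V$
be vertices of $H$. For connections in $H$,
\begin{align}
  \PP(o\lr Q_L)&\geq c^L\,\PP(o\lr Q_1),\label{eq:extend}\\
  \PP(o\lr o')&\geq c^L\,\PP(o\lr Q_1)\,\PP(o'\lr Q_L).\label{eq:glue}
\end{align}
If $\ell_1=\max_j\ell_j$, then also
\begin{equation}\label{eq:tube}
  \PP(Q_1\lr Q_L\text{ in }V,\ V\nlr\partial V^+)\geq c^L .
\end{equation}
\end{lemma}

\begin{proof}
A connected set of diameter at least $\ell_j/2$ which meets $Q_j$ has a
connected subset of diameter at least $\ell_j/2$ inside $\La_{3\ell_j}(z_j)$.
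Lemma \ref{lem:hit} applies to this subset and $Q_{j+1}$. In particular, each
path from $o$ to $Q_j$ is connected to $Q_{j+1}$ with probability at least $c$.
Theorem \ref{thm:Feng} gives $\PP(o\lr Q_{j+1})\geq c\,\PP(o\lr Q_j)$, and
\eqref{eq:extend} follows.

In the same way, $\PP(o'\lr\gamma)\geq c\,\PP(o'\lr Q_L)$ for every path
$\gamma$ from $o$ to $Q_L$. Theorem \ref{thm:Feng} with $A=Q_L$ and $T=\{o'\}$,
together with \eqref{eq:extend}, now gives \eqref{eq:glue}.

For \eqref{eq:tube}, repeat the first argument in $V$, with $Q_1$ contracted to
a vertex $o$. The union of $Q_1$ and a path from $Q_1$ to $Q_j$ is connected and
has diameter at least $\ell_j/2$. (If $Q_1$ meets $Q_j$, Lemma \ref{lem:hit}
applies directly.) Hence $\PP(Q_1\lr Q_L\text{ in }V)\geq c^L$. This event is
independent of the one in \eqref{eq:sleeve}.
\end{proof}

\subsection{Rerouting one cluster}\label{ssec:reroute}

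In the next two lemmas, connections are taken in any graph which contains the
sleeve of the corridor under consideration.

\begin{lemma}\label{lem:isolate}
Let $\calG$ be the intersection of an event determined by $\calC(S)$, an event
which does not depend on the edges of $V^+$, and a decreasing event. Then
\[
  \PP\big(\calG,\ \text{every open path from $V$ to $\partial V^+$ lies in }
  \calC(S)\big)\geq c^L\,\PP(\calG).
\]
\end{lemma}

\begin{proof}
Condition on $\calC(S)$ and on all edges which are not edges of $V^+$. Then
$\calG$ is decreasing in the remaining edges. So is the event that these edges
contain no open path from $V$ to $\partial V^+$. Apply the Harris inequality
and \eqref{eq:sleeve}.
\end{proof}

For $1\leq j\leq k$ let $S_j,F_j,U_j$ be finite sets, with $S_j\subseteq F_l$
whenever $j\neq l$. Let $\calE_j$ be an event which asks for certain open paths
in $U_j$, all starting in $S_j$. Put
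\[
  \calG:=\bigcap_{j=1}^k\big(\calE_j\cap\{S_j\nlr F_j\}\big).
\]

\begin{lemma}\label{lem:reroute}
Suppose that $V^+$ is disjoint from $S_i\cup F_i$ and from $U_j$ for all
$j\neq i$. Let $o,o'\in S_i$. Each of the following replacements of $\calE_i$
turns $\calG$ into an event of probability at least $c^L\,\PP(\calG)$:
\begin{enumerate}[(a)]
\item $\{o\lr Q_1\text{ in }U\}$ by $\{o\lr Q_L\text{ in }U\cup V\}$;
\item $\{o\lr Q_1\text{ in }U,\ o'\lr Q_L\text{ in }U'\}$, where
  $U\cap U'=\emptyset$, by $\{o\lr o'\text{ in }U\cup V\cup U'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\calG$ the sets $\calC(S_i)$ and $\calC(F_i)$ are disjoint. So Lemma
\ref{lem:isolate} with $S=S_i$ gives
\[
  \PP(\calG,\ \calC(F_i)\cap V=\emptyset)\geq c^L\,\PP(\calG).
\]
Now condition on $\calC(F_i)$. This decides every requirement on the left side
other than $\calE_i$. If these requirements hold, the complement of
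$\calC(F_i)$ contains $S_i$ and $V$ and carries independent percolation. Apply
\eqref{eq:extend} in $(U\cup V)\setminus\calC(F_i)$, or \eqref{eq:glue} in
$(U\cup V\cup U')\setminus\calC(F_i)$. In case (b) the two given connections
are conditionally independent, since $U\cap U'=\emptyset$.
\end{proof}

We finally fix $k$ directions. Choose
$y_1,\dots,y_k\in[-\frac12,\frac12]^2\times\{1\}$ at mutual distance at least
$1/\sqrt k$, and set
\begin{gather*}
  T_i:=\{x: x_3>0,\ |x/x_3-y_i|<1/(2\sqrt k)\},\\
  b:=1/(100K\sqrt k),\qquad X_i(t):=\La_{bt}(ty_i).
\end{gather*}
The cones $T_i$ are disjoint, and
\begin{equation}\label{eq:cone}
  \La_{6Kbt}(ty_i)\subseteq T_i\cap\{t/2<|x|<2t\}.
\end{equation}
For $2/b\leq t\leq t'$, the boxes $X_i(t)$ and $X_i(t')$ are joined, in either
direction, by a \emph{radial corridor}. Its cells are of the form $X_i(\cdot)$,
and its length is at most $C\sqrt k\log(2t'/t)$.

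\section{Proof of Theorems \ref{thm:main}, \ref{thm:span} and \ref{thm:qm}}

\subsection{Proof of Theorem \ref{thm:span}}\label{ssec:span}

We start with the lower bounds. Let $\ell=n/(5K\sqrt k)$ and suppose that
$\ell\geq2$. Take $k$ lines parallel to the first axis, through points of
$\{0\}\times[-n/2,n/2]^2$ at mutual distance at least $n/\sqrt k$. Along each
line place a corridor with cells of radius $\ell$, running from $x_1=-2n$ to
$x_1=2n$. These corridors have length at most $C\sqrt k$ and disjoint sleeves.
By \eqref{eq:tube} and independence, $\PP(N_n\geq k)\geq\exp(-Ck^{3/2})$. If
$\ell<2$, then $k\geq cn^2$. In this case we open the edges of $\La_n$ which are
parallel to the first axis and close the others, at cost $e^{-Cn^3}$.

Applying \eqref{eq:tube} to the radial corridors from $X_i(2n)$ to $X_i(r/2)$
gives in the same way
\begin{equation}\label{eq:apriori}
  \PP(A(r,n)\text{ has at least $k$ crossing clusters})
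  \geq\Big(\frac r{8n}\Big)^{Ck^{3/2}}
\end{equation}
for $400K\sqrt k\leq r<n$. This holds for every admissible measure.

For the upper bounds we show that
\begin{equation}\label{eq:paths}
  \PP(\La_{2n}\text{ contains $k$ disjoint open paths of diameter}\geq n)
  \leq e^{-ck^{3/2}}.
\end{equation}
Counting edges, we may assume $k\leq375n^2$. Let $M\geq40$ be a large constant
and $\ell=Mn/\sqrt k\geq2$. Lemma \ref{lem:wall} deals with bounded $k$, so we
may also assume $\ell\leq n/10$. Consider the boxes $\La_\ell(z)$ with
$z\in2\ell\ZZ^3$ which meet $\La_{2n}$. There are at most $Ck^{3/2}/M^3$ of
them. Each of the $k$ paths meets at least $n/(3\ell)$ of these boxes and
leaves the corresponding boxes $\La_{2\ell}(z)$. Hence
$\sum_z\Phi(z,\ell)\geq k^{3/2}/(3M)$.

The variables $\Phi(z,\ell)$ split into $27$ families of independent variables.
By \eqref{eq:flow} and the inequalities of H\"older and Markov, there is an
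absolute constant $\lambda>0$ such that the probability in \eqref{eq:paths} is
at most
\[
  \exp\big(Ck^{3/2}/M^3-\lambda k^{3/2}/(3M)\big).
\]
For large $M$ this proves \eqref{eq:paths}, and with it the bound on $N_n$. For
$\alpha_k^{\ZZ^3}(r,n)$, apply \eqref{eq:paths} in the edge-disjoint annuli
$A(2^jr,2^{j+1}r)$ with $0\leq j<\lfloor\log_2(n/r)\rfloor$. \qed

\subsection{Proof of Theorem \ref{thm:qm}}\label{ssec:qm}

Here the constants may depend on $k$, and $r_0$ is a large power of $4$. We
treat at the same time a version in which the inner box is a single edge $e$.
For $0\leq s\leq p_c$, let $\PP_s$ be either of the following admissible
measures.
\begin{itemize}
\item On $\HH$, the \emph{front} consists of the edges in the plane
  $\{x_3=0\}$, and $e=\{0,\mathbf e_1\}$.
\item On $\SL$, the \emph{front} consists of the edges $\{x,x+\mathbf e_3\}$
  with $x_1=x_3=0$, and $e=\{0,\mathbf e_3\}$.
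\end{itemize}
Front edges are open with probability $s$, and the other edges with probability
$p_c$.

Let $B=\La_r$ with $r\geq r_0$, or let $B=e$, $k=2$ and $\PP=\PP_s$. Let $m_0$
be the least power of $4$ with $m_0\geq r_0$ and $B\subseteq\La_{m_0}$. Write
$A(B,n)$ for $\La_n$ without the edges of $B$. Let $N(B,n)$ be the number of its
clusters which meet $B$ and $\partial\La_n$, and put
$\alpha(B,n):=\PP(N(B,n)\geq k)$. We abbreviate $\alpha(\La_t,n)$ to
$\alpha(t,n)$, and set $\alpha(n,n):=1$.

Distinct crossing clusters of an annulus contain distinct crossing clusters of
every smaller annulus inside it. So $\alpha$ is monotone, and
$\alpha(B,n)\leq\alpha(B,t)\alpha(t,n)$ by independence. Theorem \ref{thm:qm}
therefore follows from the next statement.

\begin{prop}\label{prop:qm}
If $r_0\leq t\leq n$ and $B\subseteq\La_t$, then
$\alpha(B,t)\,\alpha(t,n)\leq C\alpha(B,n)$.
\end{prop}

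Fix an ordering of $\ZZ^3$. A \emph{label} is a tuple $(o_1,\dots,o_k)$ of
distinct vertices of $B$. Given a label, let $F_i$ consist of the $o_j$ with
$j\neq i$ and of the vertices of $B$ which precede $o_i$. Thus $o_i\nlr F_i$ for
all $i$ means that the $o_i$ are the first vertices of $B$ in $k$ distinct
clusters. In the rest of this subsection $m$ is a power of $4$. For $m\geq4m_0$
define
\begin{gather*}
  U_i(m):=(\La_{m/2}\cup T_i)\cap\La_{2m},\\
  \Sep(m):=\sum_{\text{labels}}
  \PP\big(o_i\lr X_i(m)\text{ in }U_i(m)\text{ and }o_i\nlr F_i
  \text{ for all }i\big),
\end{gather*}
where connections are in $\ZZ^3$ without the edges of $B$.

There is also an inward version. Let $m_1$ be the largest power of $4$ with
$m_1\leq n$. For $m\leq m_1/4$, define $\Sep'(m)$ by the same formula in the
graph $\La_n$. In it $B$ is replaced by $\partial\La_n$, giving labels $(o_i')$
and sets $F_i'$, and $U_i(m)$ is replaced by
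\[
  U_i'(m):=(\{|x|\geq2m\}\cup T_i)\cap\{m/2\leq|x|\leq n\}.
\]

\begin{lemma}[Separation]\label{lem:sep}
We have $\alpha(B,m)\leq C\Sep(4m)$ for $m\geq m_0$, and
$\alpha(m,n)\leq C\Sep'(m/4)$ for $r_0\leq m\leq m_1$.
\end{lemma}

\begin{proof}
We prove the first bound, and then list the changes for the second. We claim
that
\begin{gather}
  \Sep(4m_0)\geq c,\qquad \Sep(4m)\geq c_0\Sep(m)\quad(m\geq4m_0),
  \label{eq:sep1}\\
  \alpha(B,4m)\leq\tfrac12c_0\,\alpha(B,m)+C\Sep(16m)\quad(m\geq m_0),
  \label{eq:sep2}
\end{gather}
where $c_0$ does not depend on $r_0$. Given this, the ratio
$\rho(m)=\alpha(B,m)/\Sep(4m)$ satisfies $\rho(m_0)\leq C$ and
$\rho(4m)\leq\rho(m)/2+C$, so it is bounded.

For $B=\La_r$, the first bound in \eqref{eq:sep1} follows from \eqref{eq:tube}
for the radial corridors from $X_i(4m_0)$ to $X_i(r/2)$. For $B=e$ the scale
$m_0$ is fixed. We then open two suitable disjoint paths from the ends of $e$,
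using no front edges, and close all other edges touching them. For the second
bound, apply Lemma \ref{lem:reroute}(a) for $i=1,\dots,k$ in turn, with the
radial corridor from $X_i(m)$ to $X_i(4m)$. Its hypotheses hold by
\eqref{eq:cone}, and the new paths lie in $U_i(4m)$.

We turn to \eqref{eq:sep2}. The \emph{tip} of a crossing cluster $\calC$ of
$A(m,2m)$ is its first vertex $w$ in $\partial\La_{2m}$. Call the configuration
in $A(m,4m)$ \emph{good} if
\begin{enumerate}[(G1)]
\item it has no open path of diameter at least $\eta m/2$ in
  $\{|x_3|\leq\eta'm\}$, and
\item for each crossing cluster $\calC$ of $A(m,2m)$, with tip $w$, no open path
  disjoint from $\calC$ joins $\La_{10\eta m}(w)$ to $\partial\La_{m/2}(w)$.
\end{enumerate}
The event that a given set is a cluster depends only on the edges touching that
set. So by \eqref{eq:flow} and \eqref{eq:onearm}, (G2) fails with probability at
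most
\[
  \EE N(\La_m,2m)\,\pi(10\eta m,m/2)\leq C\eta^\kappa
\]
for large $m$. Choose $\eta$ small, then $\eta'$ by Lemma \ref{lem:slab}, so
that the configuration is good with probability at least $1-c_0/2$ for
$m\geq r_0$. Goodness is independent of $N(B,m)$. It remains to show that
\begin{equation}\label{eq:sep3}
  \PP(N(B,4m)\geq k,\ \text{good})\leq C\Sep(16m).
\end{equation}

On this event choose $k$ crossing clusters of $A(B,4m)$, and let $o_i$ be the
first vertex of $B$ in the $i$th one. Inside $\La_{2m}$, the vertex $o_i$ is
joined to a crossing cluster $\calC_i$ of $A(m,2m)$. By (G1), $\calC_i$ has a
vertex $v_i$ within distance $\eta m$ of its tip whose third coordinate exceeds
$\eta'm$ in absolute value. By (G2), the other $k-1$ chosen clusters avoid
$\La_{9\eta m}(v_i)$. So $(v_i/m)_i$ belongs to the compact set of tuples
$u\in\overline\KK{}^k$ with
\[
  \big||u_i|-2\big|\leq\eta,\qquad|(u_i)_3|\geq\eta',\qquad
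  |u_i-u_j|\geq9\eta\quad(i\neq j).
\]

For each such $u$ there are $k$ disjoint polygonal arcs in $\KK$ of the
following form. The $i$th arc goes straight from $u_i$ to $(1+\eta)u_i$,
continues in $\KK\cap\{2<|x|<5\}$ to $4y_i$, and then goes straight to $16y_i$.
Indeed, the straight parts are disjoint, and a connected open subset of $\RR^3$
stays connected when finitely many segments are removed. Dilate the arcs by $m$
and place along them corridors with cells of radius $\delta m$. Put
\[
  W_j:=\La_{2m}\setminus\bigcup_{l\neq j}\La_{8\eta m}(mu_l).
\]
If $\delta=\delta(u)\leq\eta$ is small enough, the sleeves are disjoint and lie
in $\KK$. Moreover, the $i$th sleeve lies in $U_i(16m)$ and avoids $B$ and all
$W_j$ with $j\neq i$, and the last cell of the $i$th corridor lies in
$X_i(16m)$. By compactness we can fix finitely many $u$, independently of $m$,
whose $\delta(u)$-neighbourhoods cover all the tuples. We enlarge $r_0$ so that
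$\delta(u)r_0\geq2$ for each of them.

Thus the event in \eqref{eq:sep3} implies that for one of these $u$ and some
label,
\[
  o_i\lr\La_{\delta m}(mu_i)\text{ in }W_i
  \quad\text{and}\quad o_i\nlr F_i\text{ in }A(B,4m)\qquad\text{for all }i.
\]
By Observation \ref{obs:confine} we may add the requirement
$\La_{2m}\nlr\partial\La_{4m}$ at constant cost. Then $o_i\nlr F_i$ holds in the
whole graph. Now apply Lemma \ref{lem:reroute}(a) along the $k$ corridors in
turn, and sum over the labels and over $u$. This proves \eqref{eq:sep3}.

For the second bound of the lemma, radial corridors from $X_i(2n)$ to
$X_i(m_1/4)$ give $\Sep'(m_1/4)\geq c$. Those from $X_i(m)$ to $X_i(m/4)$ give
$\Sep'(m/4)\geq c_0\Sep'(m)$. The analogue of \eqref{eq:sep2} is
\[
  \alpha(m,n)\leq\tfrac12c_0\,\alpha(4m,n)+C\Sep'(m/4).
\]
To prove it, use the crossing clusters of $A(2m,4m)$, again with tips in
$\partial\La_{2m}$. Replace $\La_{2m}$ by $\{2m\leq|x|\leq n\}$ in $W_j$, and
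use the wall $\{|x|\geq2m\}\nlr\La_m$. The $i$th arc now goes straight to
$(1-\eta)u_i$, continues in $\KK\cap\{2/3<|x|<2\}$ to $y_i$, and then goes
straight to $y_i/4$. The rest of the argument is unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:qm}]
If $m_1<1024m_0$, then $\alpha(B,n)\geq c$, by \eqref{eq:apriori} or, for $B=e$,
by prescribing boundedly many edges. Otherwise let $4m_0\leq m\leq m_1/256$.
Take one event from the sum $\Sep(m)$ and one from the sum $\Sep'(64m)$. By
Observation \ref{obs:confine}, at constant cost we may add
$\La_{2m}\nlr\partial\La_{4m}$ to the first and $\{|x|\geq32m\}\nlr\La_{16m}$ to
the second. The resulting events are independent. Together they imply
$\{o_i,o_i'\}\nlr F_i\cup F_i'$ in $A(B,n)$ for all $i$.

Apply Lemma \ref{lem:reroute}(b) for each $i$, with the radial corridor from
$X_i(m)$ to $X_i(64m)$. In the event so obtained, $o_i$ and $o_i'$ are the first
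vertices of $B$ and of $\partial\La_n$ in the $i$th of $k$ distinct crossing
clusters. Summing over both labels, and writing $N=N(B,n)$, we get
\[
  \Sep(m)\Sep'(64m)\leq C\,\EE[N(N-1)\cdots(N-k+1)]\leq C\alpha(B,n).
\]
For the last step, reveal the clusters of the vertices of $B$ one by one. Once
$k$ crossing clusters have been found, each further one appears with conditional
probability at most $1-c$, by \eqref{eq:flow}.

By Lemma \ref{lem:sep}, $\alpha(B,m/4)\,\alpha(256m,n)\leq C\alpha(B,n)$. Choose
$m$ so that $m/4\leq t$ or $m/4=m_0$, and so that $256m\geq t$ or $256m=m_1$.
The proposition follows from monotonicity and the bounds $\alpha(B,m_0)\geq c$
and $\alpha(m_1,n)\geq c$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: the half-space and the slit}
\label{ssec:bdry}

Take $k=2$, and write $\alpha_s(n)$ for $\alpha(e,n)$ under $\PP_s$. Let $D$ be
the dimension of the front, so that $D=2$ for $\HH$ and $D=1$ for $\SL$. We show
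that
\begin{equation}\label{eq:goal}
  \alpha_s(n)\asymp n^{-D-1}\qquad\text{uniformly in }s\in[0,p_c].
\end{equation}
This suffices. Indeed, Proposition \ref{prop:qm} gives
$\alpha(r,n)\asymp\alpha_s(n)/\alpha_s(r)$ for $r\geq r_0$, while
$\alpha_s(n)\leq\alpha(r,n)\leq\alpha(r_0,n)$ for $r<r_0\leq n$.

By Proposition \ref{prop:qm} and \eqref{eq:apriori}, we have
$\alpha_s(t)\leq C\alpha_s(2t)$ for all $t\geq1$. We use this without further
mention. By monotonicity we may assume that $n$ is a large power of $4$.

The idea is to move the front continuously, by lowering $s$ from $p_c$ to $0$ in
one layer after another. We work in the finite graph
\[
  (\ZZ/10n\ZZ)^2\times[0,5n]\quad\text{or}\quad
  [-5n,5n]\times(\ZZ/10n\ZZ)\times[-5n,5n]
\]
for $\HH$ and $\SL$, respectively. For $0\leq j\leq J:=\lfloor bn\rfloor$, let
$\PP_{j,s}$ be the version of $\PP_s$ on this graph, translated by
$j\mathbf e_3$ for $\HH$ and by $j\mathbf e_1$ for $\SL$. Let
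\[
  Y_i:=\La_{2bn}(ny_i),\qquad g_j(s):=\PP_{j,s}(Y_1\lr Y_2).
\]
Below, pivotal means pivotal for $\{Y_1\lr Y_2\}$. We have
$g_j(0)=g_{j+1}(p_c)$. For $\SL$ the two measures coincide. For $\HH$, the
vertices at height $j$ are dead ends when $s=0$. We claim that
\begin{equation}\label{eq:telescope}
  \sum_{j=0}^{J-1}\big(g_j(p_c)-g_j(0)\big)=g_0(p_c)-g_J(p_c)\in[c,1].
\end{equation}

For the lower bound, fix a simple polygonal arc from $y_1$ to $y_2$ in
$\KK\cap\{|x|<2\}$, which meets the cube of radius $2b$ around each $y_i$ in a
single segment. For $\HH$, let it descend to height $b/2$. For $\SL$, let it
cross the plane $\{x_3=0\}$ twice, vertically, at points with $x_1=b/2$. Dilate
the arc by $n$ and place along it a corridor with cells of radius $\delta n$,
where $\delta$ is small and fixed. Put $U=Y_1\cup V\cup Y_2$. By \eqref{eq:tube},
Lemma \ref{lem:wall} and Observation \ref{obs:confine}, with
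$\PP_{0,p_c}$-probability at least $c$ we have $Y_1\lr Y_2$ in $V$, while no
open path from $U$ reaches distance $\delta n$ from $U$. On this event, closing
the edges which are absent under $\PP_{J,p_c}$ disconnects $Y_1$ from $Y_2$.
This proves \eqref{eq:telescope}.

Call a front edge \emph{central} if it equals $e+v$ with $|v|\leq bn$. For each
$j$, the number of central edges and the number of all front edges are both of
order $n^D$. Put
\[
  \Sigma_s(n):=\sum_{t=1}^nt^{D-1}\alpha_s(t)\geq c .
\]

\begin{lemma}\label{lem:piv}
Let $f$ be a front edge. Uniformly in $j$ and $s$:
\begin{enumerate}[(a)]
\item $\PP_{j,s}(f\text{ is pivotal})\leq C\alpha_s(n)$.
\item If $f$ is central, then $\PP_{j,s}(f\text{ is pivotal})\geq c\,\alpha_s(n)$.
\item Let $\mathcal P(f,f')$ be the event that each of $f,f'$ is pivotal for
  some state of the other. Summing over the front edges $f'\neq f$,
  \[
    \sum_{f'}\PP_{j,s}(\mathcal P(f,f'))\leq C\alpha_s(n)\Sigma_s(n).
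  \]
\end{enumerate}
\end{lemma}

\begin{proof}
The front is at distance more than $n/2$ from $Y_1\cup Y_2$, and all front edges
are equivalent under symmetries. When a pivotal edge is removed, its ends lie in
distinct clusters which reach $Y_1$ and $Y_2$. So the probability in (a) is at
most $\alpha_s(n/2)$.

For (b), let $f=e+v$. Lemma \ref{lem:sep} gives $\Sep(n)\geq c\,\alpha_s(n)$,
and there are only two labels. Use Observation \ref{obs:confine} to confine the
two clusters to $\La_{4n}$, and translate by $v$. We find an ordering $o_1,o_2$
of the ends of $f$ such that, in the finite graph without $f$,
\[
  \PP_{j,s}\big(o_i\lr Y_i\text{ in }v+U_i(n)\text{ for }i=1,2,\
  o_1\nlr o_2\big)\geq c\,\alpha_s(n).
\]
Regard $\La_{3bn}(v+ny_i)\supseteq Y_i$ as a corridor of length one. By
\eqref{eq:cone}, its sleeve avoids $v+U_{3-i}(n)$. Lemma \ref{lem:isolate} with
$i=2$ and $S=\{o_2\}$ lets us add the decreasing requirement $o_1\nlr Y_2$ at
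constant cost. Apply the lemma again with $i=1$ and $S=\{o_1\}$. Then an open
path from $Y_1$ to $Y_2$ would lie in $\calC(o_1)$, so there is no such path.
Hence $f$ is pivotal.

For (c), represent each edge by its lower endpoint, and let $t\leq5n$ be the
distance between $f$ and $f'$, or $1$ if this distance is $0$. If
$r_0\leq t\leq n/8$, then $\mathcal P(f,f')$ forces two distinct crossing
clusters around $f$ and around $f'$ up to radius $t/4$. It also forces two in
the annulus around $f$ with radii $2t$ and $n/2$. By independence and
Proposition \ref{prop:qm},
\[
  \PP_{j,s}(\mathcal P(f,f'))\leq\alpha_s(t/4)^2\,\alpha(2t,n/2)
  \leq C\alpha_s(t)\alpha_s(n).
\]
The final bound also holds in the remaining cases. For $t<r_0$ we use
$\alpha(2r_0,n/2)$ in the middle, and for $t>n/8$ we use $\alpha_s(n/32)^2$.
Each value of $t$ occurs for at most $Ct^{D-1}$ edges $f'$, and (c) follows.
\end{proof}

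\begin{proof}[Proof of the upper bound in \eqref{eq:goal}]
Let $Z$ be the number of central edges which are pivotal and open if
$s\geq p_c/2$, or pivotal and closed if $s<p_c/2$. Lemma \ref{lem:piv} gives
\[
  \EE_{j,s}Z\geq cn^D\alpha_s(n),\qquad
  \EE_{j,s}Z^2\leq Cn^D\alpha_s(n)\Sigma_s(n).
\]
Couple the measures $\PP_{j,\cdot}$ monotonically. If $Z>0$, then $Y_1\nlr Y_2$
at parameter $0$. Furthermore, $Y_1\lr Y_2$ at parameter $p_c$ with conditional
probability at least $p_c/2$. In the first case this connection is already
present, and in the second it suffices that one given closed edge opens. Thus
\[
  g_j(p_c)-g_j(0)\geq c\,\PP_{j,s}(Z>0)\geq cn^D\alpha_s(n)/\Sigma_s(n).
\]
Summing over $j$ and using \eqref{eq:telescope}, we obtain
\begin{equation}\label{eq:boot}
  \alpha_s(n)\leq Cn^{-D-1}\Sigma_s(n).
\end{equation}
Consequently
\[
  \Sigma_s(4n)\leq\Sigma_s(n)+Cn^D\alpha_s(n)\leq(1+C/n)\Sigma_s(n).
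\]
The product of the factors $1+C/n$ over the powers of $4$ converges. So
$\Sigma_s(n)\leq C$ uniformly in $s$ and $n$, and \eqref{eq:boot} is the
required bound.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:goal}]
By \eqref{eq:telescope} there are $j$ and $s_*$ with $g_j'(s_*)\geq c/n$.
Russo's formula and Lemma \ref{lem:piv}(a) then give
$\alpha_{s_*}(n)\geq cn^{-D-1}$.

It remains to compare different values of $s$. Fix a central edge $f$ and let
$\beta(s):=\PP_{j,s}(f\text{ is pivotal})$, so that $\beta(s)\asymp\alpha_s(n)$.
If the state of $f'$ decides whether $f$ is pivotal, then $\mathcal P(f,f')$
occurs. By Lemma \ref{lem:piv}(c) and the bound $\Sigma_s(n)\leq C$,
\[
  |\beta'(s)|\leq\sum_{f'}\PP_{j,s}(\mathcal P(f,f'))\leq C\beta(s).
\]
Hence $\beta(s)\asymp\beta(s_*)$, and $\alpha_s(n)\geq cn^{-D-1}$ for all
$s\in[0,p_c]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: the bulk}\label{ssec:bulk}

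We return to critical percolation on $\ZZ^3$. Note that $\psi$ is
non-increasing. If $x\lr U$, then every self-avoiding open path from $x$ to $U$
passes the pivotal edges for this connection in the same order. So we may speak
of the last pivotal edge, whenever there is one.

\begin{proof}[Proof of the upper bound for $\psi$]
For $v\in\La_n$ let $f_v=\{v,v+\mathbf e_1\}$, and let $\calC_v$ be the cluster
of $v$ in $\La_{5n}$ without $f_v$. Let $\mathcal J_v$ be the event that
\begin{itemize}
\item $f_v$ is open,
\item $\calC_v$ meets $\partial\La_{2n}$ but not $\partial\La_{5n}$, and
\item two edge-disjoint open paths avoiding $f_v$ join $v+\mathbf e_1$ to
  $\partial\La_{5n}$.
\end{itemize}
With probability at least $\psi(6n)$, the last condition holds and $\calC_v$
meets $\partial\La_{2n}$ without containing $v+\mathbf e_1$. Condition on the
cluster of $v+\mathbf e_1$ in $\La_{5n}$ without $f_v$. In its complement, the
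events $v\lr\partial\La_{2n}$ and $\La_{2n}\nlr\partial\La_{4n}$ are
independent, and the second has probability at least $c$. Hence
$\PP(\mathcal J_v)\geq c\,\psi(6n)$.

On $\mathcal J_v$, the edge $f_v$ is the last pivotal edge for
$x\lr\partial\La_{5n}$, for every $x\in\calC_v$. So the sets $\calC_v$ for which
$\mathcal J_v$ occurs are disjoint. Each of them joins $\La_n$ to
$\partial\La_{2n}$. By \eqref{eq:flow},
\[
  cn^3\psi(6n)\leq\sum_{v\in\La_n}\PP(\mathcal J_v)\leq\EE\Phi(0,n)\leq C.
  \qedhere
\]
\end{proof}

\begin{proof}[Proof of the lower bound for $\psi$]
Given $m\geq1$, let $r=3m$ and $n=2Mr$, where $M$ is a large integer. Put
$v_1=0$, $v_2=2n\mathbf e_1$ and $v_3=-2n\mathbf e_1$. Let $\mathcal T$ be the
event that these three vertices are connected in $\La_{Kn}$.

We first work in the graph $\La_{Kn}$. Let $\gamma$ be any path from $v_1$ to
$v_2$. Lemma \ref{lem:hit} and Theorem \ref{thm:Feng}, with $o=v_3$ and
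$A=\partial\La_n(v_3)$, give $\PP(v_3\lr\gamma)\geq c\pi(n)$. A second
application of Theorem \ref{thm:Feng}, together with \eqref{eq:twopoint}, gives
\[
  \PP(\mathcal T)\geq c\pi(n)^3 ,
\]
where $c$ does not depend on $M$.

Let $\mathcal T'$ be the part of $\mathcal T$ on which none of the three annuli
$v_i+A(r,n/2)$ has two edge-disjoint open crossings. By independence, the BK
inequality and \eqref{eq:onearm},
\[
  \PP(\mathcal T\setminus\mathcal T')\leq3\pi(r)^3\pi(r,n/2)^4
  \leq CM^{-\kappa}\pi(n)^3 .
\]
Fix $M$ so large that $\PP(\mathcal T')\geq c\pi(n)^3$.

Suppose that $\mathcal T'$ occurs. By Menger's theorem in the annulus around
$v_1$, there is a pivotal edge for $v_1\lr\{v_2,v_3\}$ in $\ZZ^3$. Let $\{u,w\}$
be the last one. It lies in $\La_{Kn}$. Its removal splits the cluster into a
part containing $u$ and $v_1$, and a part containing $w$, $v_2$ and $v_3$.

We check that $w$ is far from the three vertices. If $w\in\La_r(v_2)$, then the
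paths from $w$ to $v_1$ and to $v_3$ would give two edge-disjoint crossings of
the annulus around $v_2$. So $w\notin\La_r(v_2)$, and likewise
$w\notin\La_r(v_3)$. As $\{u,w\}$ is the last pivotal edge, Menger's theorem
gives two edge-disjoint open paths from $w$ to $\{v_2,v_3\}$. This also excludes
$w\in\La_r(v_1)$.

Thus the four boxes $\La_m(u)$ and $\La_m(v_i)$ are disjoint. A copy of the event
defining $\psi(m)$ occurs in the first, and a one-arm event occurs in each of the
others. Summing over $(u,w)$, we get
\[
  c\pi(n)^3\leq Cn^3\psi(m)\pi(m)^3 .
\]
Since $n=6Mm$, \eqref{eq:onearm} gives $\psi(m)\geq cm^{-3}$. This completes the
proof of Theorem \ref{thm:main}.
\end{proof}

\end{document}
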